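# Enough vector bundles, and moduli of sheaves, on stacks with projective coarse space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nironi constructed projective moduli spaces of semistable sheaves on a stack with projective coarse space, assuming that the stack is tame, Deligne–Mumford, a global quotient, and defined over an algebraically closed field. We remove all four assumptions. The main step is to prove that every Noetherian stack with finite inertia and quasi-projective coarse space is a global quotient and has the resolution property. We also obtain a canonical notion of Gieseker stability, which involves no choice of generating sheaf.

## 1. Introduction

### Previous results

Nironi [Ni] constructed projective moduli spaces of semistable sheaves on tame Deligne–Mumford global quotient stacks with projective coarse space, over an algebraically closed field. His stability condition depends on a generating sheaf in the sense of Olsson–Starr [OS]. Sun [Su] allowed the base to be an algebraic space of finite type over such a field, with the same hypotheses on the stack. In the wild case, Das–Majumder [DM] treated vector bundles on orbifold curves.

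A generating sheaf can exist only on a global quotient. Whether every separated Deligne–Mumford stack is a global quotient is a long-standing question [EHKV, To], listed as open in the 2026 survey [AH, §2.1]. For quasi-projective coarse spaces, the main known cases are:

* smooth Deligne–Mumford stacks, by Kresch–Vistoli [KV] (generically tame, over a field), Bragg–Hall–Mathur [BHM] (over a field) and Olander–Olsson [OO] (over a normal Noetherian base);
* $\mu_n$-gerbes, by Gabber's theorem [dJ], and further classes of gerbes [BHM, OO];
* normal tame stacks of dimension two, by Mathur [Ma].

Pardon [Pa] proved the topological analogue. We settle the case of a quasi-projective coarse space, with no restriction on singularities, dimension or characteristic.

### New results

Call $\pi:\mathcal X\to X$ a *finite stack* over a Noetherian scheme $X$ if $\mathcal X$ is algebraic and $\pi$ is proper and quasi-finite with finite diagonal. By Keel–Mori, this covers the coarse space map of any stack with finite inertia, of finite type over a Noetherian base, whose coarse space is a scheme. The notion is stable under base change.

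A vector bundle on $\mathcal X$ is *regular* if it has constant positive rank and its fibre at every geometric point $\xi\in\mathcal X(k)$ is a sum of copies of the regular representation $k[G_\xi]$ of the stabilizer group scheme.

Let $K(\mathcal X)$ be the Grothendieck group of regular bundles and their short exact sequences. Tensor product makes it a commutative ring, possibly without unit. A regular bundle $R$ is *balanced* if $[R]/\operatorname{rk}R$ is idempotent in $K(\mathcal X)_{\mathbb Q}$.

**Theorem A.** *Let $\mathcal X$ be a finite stack over a Noetherian scheme $X$ with an ample line bundle. Then $\mathcal X$ has a balanced regular bundle $R$, and the class $[R]/\operatorname{rk}R$ does not depend on the choice of such $R$. Moreover, $\mathcal X\cong[Y/\mathrm{GL}_r]$ for a scheme $Y$ affine over $X$, and every coherent sheaf on $\mathcal X$ is a quotient of a vector bundle.*

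In particular, by [Kr, Theorem 5.3], every Deligne–Mumford stack that is proper over a field of characteristic zero and has projective coarse space embeds in a smooth one with these properties.

Call a vector bundle $E$ *generating* if $\operatorname{Hom}(E,-)$ is exact and faithful on $\operatorname{QCoh}(\mathcal X_U)$ for every affine open $U\subset X$. For tame stacks this is the notion used in [OS, Ni]. Regular bundles are generating (Lemma 2).

Suppose $X$ is projective over $S$, with $\mathcal O(1)$ relatively very ample. For a coherent sheaf $F$ on a geometric fibre $\mathcal X_k$, put
$$P_E(F,t)=\chi\big(X_k,\ \pi_*\mathcal Hom(E_k,F)(t)\big).$$
As in [Ni], $F$ is *semistable* if it is pure and no nonzero subsheaf has a larger reduced polynomial. It is *stable* if, in addition, every proper nonzero subsheaf has a smaller one.

**Theorem B.** *Let $S$ be a Noetherian scheme. Let $\mathcal X$ be an algebraic stack of finite type over $S$ with finite inertia, whose coarse space $X$ is projective over $S$. Fix $\mathcal O(1)$.*

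1. *If $S$ has an ample line bundle, for example if $S$ is affine, then $\mathcal X$ has a generating sheaf, and even a balanced one $R$. The polynomial $P_{\rm can}(F)=P_R(F)/\operatorname{rk}R$ does not depend on the balanced bundle $R$.*
2. *For every generating sheaf $E$ and polynomial $P$, the stack $\mathcal M$ of flat, finitely presented families of semistable sheaves with $P_E=P$ is algebraic and of finite type over $S$. It has an adequate moduli space $M$ that is projective over $S$.*
3. *The geometric points of $M$ are the S-equivalence classes of semistable sheaves. The stable locus of $\mathcal M$ is a $\mathbb G_m$-gerbe over an open subscheme of $M$.*

Adequate moduli spaces are those of Alper [Al]; in characteristic zero they are good moduli spaces.

By (1), over any Noetherian ring the pair $(\mathcal X,\mathcal O(1))$ alone determines projective moduli spaces of sheaves. For a scheme, $P_{\rm can}$ is the usual Hilbert polynomial. For $[Y/G]$ with $G$ a finite group, of any order, it is $\chi(Y,F|_Y(t))/|G|$.

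### Method and credit

The idea of shrinking the bad locus of a sheaf by taking the kernel of a general map to a tensor product comes from de Jong's proof of Gabber's theorem [dJ]. That proof uses the local triviality of a gerbe, which is not available here. We replace it by two devices:

* the uniqueness of idempotents in $K(\mathcal X)_{\mathbb Q}$, which lets us glue bundles over affine schemes;
* a three-sheaf construction modelled on the majority polynomial $ab+bc+ca-2abc$.

Lemma 5 is a variant of Serre's general position argument. Using K-theory in the affine case goes back to Gabber and Hoobler for Brauer groups. Regular bundles are also what Pardon constructs in topology.

For Theorem B we use a Morita equivalence, as Chan–Ingalls and Lieblich did in other settings. We then follow the method of Simpson and Le Potier [Si; HL, §4.4], with Langer's bounds, as Nironi does.

## 2. Local theory

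In §§2–5, $\pi:\mathcal X\to X$ is a nonempty finite stack. Replacing $X$ by the scheme-theoretic image, we assume that $\pi$ is surjective. "Over $U$" means on $\mathcal X\times_XU$, and "at $x$" means over $\operatorname{Spec}\mathcal O_{X,x}$. We write $F^s$ for a direct sum of $s$ copies of $F$.

The functor $\pi_*$ preserves coherence and commutes with flat base change. So morphisms of coherent sheaves at $x$, and equalities between them, extend over a neighbourhood of $x$.

For a finite group scheme $G$ over a field, the representation $k[G]$ is projective, injective and self-dual, and $k[G]\otimes V\cong k[G]^{\dim V}$ [Ja, I.3, I.8]. Together with Krull–Schmidt, this gives the following.

**Lemma 1.** *Regularity is preserved by base change in $X$, direct sums, duals, and tensor products with vector bundles of constant positive rank. The kernel of a surjection of regular bundles is regular or zero.* ∎

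**Lemma 2.**

(a) *Regular bundles exist étale locally on $X$.*

(b) *Every regular bundle is generating.*

(c) *Two regular bundles of the same rank are isomorphic at every $x\in X$.*

*Proof.* We first note that a base change between affine schemes preserves projective objects and projective generators of $\operatorname{QCoh}$, because pushforward is exact and faithful. Conversely, by flat base change, the generating property can be checked over the henselizations of $X$. In particular it is preserved by arbitrary base change.

*Claim.* If $X$ is local, $R$ and $R'$ are regular of equal rank, and $R$ is projective in $\operatorname{QCoh}(\mathcal X)$, then $R\cong R'$.

Let $\kappa$ be the residue field and $k$ its algebraic closure. The stack $(\mathcal X_k)_{\rm red}$ is a finite disjoint union of stacks $BG_\xi$, so $R$ and $R'$ are isomorphic on it. Since $R_k$ is projective, this isomorphism lifts to a map $R_k\to R'_k$, which is an isomorphism by Nakayama's lemma.

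This isomorphism is defined over a finite extension of $\kappa$, say of degree $n$. Pushing forward gives $R_\kappa^n\cong (R'_\kappa)^n$. Hom spaces in $\operatorname{Coh}(\mathcal X_\kappa)$ are finite-dimensional, so Krull–Schmidt gives $R_\kappa\cong R'_\kappa$. Lift once more to a map $R\to R'$. It is an isomorphism along the closed fibre, hence everywhere, because $\pi$ is closed. This proves the claim.

Now let $X$ be henselian local. There is a flat quasi-finite surjection $W\to\mathcal X$ from an affine scheme [St, Tag 06MF]. Let $Z\subset W$ be the open and closed part that is finite over $X$ and contains the closed fibre. The map $f:Z\to\mathcal X$ is flat, and it is finite because $\pi$ has finite diagonal. Its image is open and contains the closed fibre, so $f$ is surjective. Taking several copies of $Z$ over each connected component of $\mathcal X$, we make its degree constant.

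Put $R_0=(f_*\mathcal O_Z)^\vee$. Then $\operatorname{Hom}(R_0,F)=\Gamma(Z,f^*F)$, so $R_0$ is a projective generator.

To see that $R_0$ is regular, let $\xi$ be a geometric point. The group $G_\xi$ acts freely on $Z_\xi=Z\times_{\mathcal X}\operatorname{Spec}k$, so $Z_\xi$ is a torsor over the finite $k$-scheme $Z_\xi/G_\xi$. A composition series of the coordinate ring of this quotient induces a filtration of $\Gamma(Z_\xi,\mathcal O)$ with factors $k[G_\xi]$. The filtration splits, so $R_0$ is regular.

Spreading $f$ out to an étale neighbourhood proves (a). If $R$ is any regular bundle, the claim gives $R^{\operatorname{rk}R_0}\cong R_0^{\operatorname{rk}R}$ over each henselization. This proves (b). Part (c) follows from (b) and the claim. ∎

**Lemma 3.** *Let $X$ be local with maximal ideal $\mathfrak m$, and let $F$ be coherent on $\mathcal X$. Let $u:F^j\to F^s$ be split injective, with $j\le s$. Then $u$ is the restriction to the first $j$ summands of an automorphism of $F^s$. Every map congruent to $u$ modulo $\mathfrak m\operatorname{Hom}(F^j,F^s)$ is also split injective.*

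*Proof.* The ring $\Lambda=\operatorname{End}(F)$ is finite over $\Gamma(X,\mathcal O)$. So $\mathfrak m\Lambda\subset\operatorname{rad}\Lambda$, and $\Lambda/\operatorname{rad}\Lambda$ is semisimple.

Summands of finite sums of copies of $F$ correspond to finitely generated projective $\Lambda$-modules. These are determined by their reductions modulo the radical, so they satisfy cancellation. Hence $\operatorname{coker}u\cong F^{s-j}$, which proves the first assertion. For the second, if $vu=1$ and $u'\equiv u$, then $vu'$ is the identity modulo the radical, so it is invertible. ∎

## 3. General position

From now until the end of §5, $X$ has an ample line bundle $L$, which we take to be globally generated. Write $F(n)=F\otimes\pi^*L^{\otimes n}$.

**Lemma 4.** *Let $F,G$ be coherent on $\mathcal X$, and let $\Sigma\subset X$ be a finite set of closed points. Suppose a map $\varphi_x:F\to G$ at $x$ is given for each $x\in\Sigma$. Then there is a map $\varphi:F(-n)\to G$, for some $n$, which after trivializing $L^{\otimes n}$ near $\Sigma$ is congruent to each $\varphi_x$ modulo $\mathfrak m_x$.*

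*Proof.* Let $\mathcal H=\pi_*\mathcal Hom(F,G)$. Choose a section $\sigma$ of a power of $L$ such that $X_\sigma$ is affine and contains $\Sigma$. By the Chinese remainder theorem, some section of $\mathcal H$ on $X_\sigma$ has the prescribed values in the fibres $\mathcal H_x/\mathfrak m_x\mathcal H_x$. After multiplication by a power of $\sigma$, it extends to $X$. ∎

**Lemma 5.** *Assume that $X$ is of finite type over $\mathbb Z$. Let $F_1,\dots,F_m,G$ be coherent on $\mathcal X$, and let $U\subset X$ be open. Suppose that over $U$ the $F_i$ are regular of rank $a$ and $G$ is regular of rank $sa$, where $m-s\ge\dim X$.*

*Let $T\subset X\setminus U$ be a finite set of closed points. For each $t\in T$, suppose we are given an $s$-element set $I_t\subset\{1,\dots,m\}$ and a coherent sheaf $M_t$ at $t$ such that, at $t$,*
$$F_i\cong M_t\quad(i\in I_t),\qquad G\cong M_t^s.$$

*Then there are integers $n_i$ and a map $\psi:\bigoplus_iF_i(-n_i)\to G$ such that:*

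* *$\psi$ is surjective over $U$;*
* *for each $t\in T$, the restriction of $\psi$ to $\bigoplus_{i\in I_t}F_i(-n_i)$ is an isomorphism over a neighbourhood of $t$.*

*Proof.* For a set of indices $J$, write $\psi_J$ for the restriction of $\psi$ to the corresponding summands. We choose the components $\psi_1,\psi_2,\dots$ in turn.

Once $\psi_1,\dots,\psi_k$ are chosen, define $\rho_k(x)$, for $x\in U$, to be the largest size of a set $J\subset\{1,\dots,k\}$ such that $\psi_J$ is split injective at $x$. Then $\rho_k\le s$, and the sets $D_{k,j}=\{\rho_k\le j\}$ are closed in $U$. We maintain two conditions:

(i) $\dim D_{k,j}\le\dim X-k+j$ for $0\le j<s$, where a negative bound means that the set is empty;

(ii) $\psi_{I_t\cap\{1,\dots,k\}}$ is split injective at $t$, for every $t\in T$.

Both hold for $k=0$. Suppose they hold for some $k<m$.

For each $j<s$, consider the irreducible components of $D_{k,j}$ of dimension exactly $\dim X-k+j$. By (i), none of them lies in $D_{k,j-1}$, where $D_{k,-1}=\emptyset$. As $X$ is Jacobson, each contains a point $x$ that is closed in $X$ and has $\rho_k(x)=j$. Choose one such point on each component, together with a set $J_x$ that realizes $\rho_k(x)$.

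At such a point $x$, Lemma 2(c) gives $F_i\cong F_1$ for all $i$, and $G\cong F_1^s$. By Lemma 3, there is a map $F_{k+1}\to G$ at $x$ that enlarges $\psi_{J_x}$ to a split injection on $j+1$ summands. Likewise, at each $t\in T$ with $k+1\in I_t$, there is a map that enlarges the split injection in (ii).

By Lemma 3, these finitely many requirements depend only on the maps modulo the maximal ideals. Lemma 4 gives a map $\psi_{k+1}$ that meets all of them. Then (ii) holds for $k+1$. So does (i), because $D_{k+1,j}$ is a closed subset of $D_{k,j}$ that omits a point of each component considered above.

Finally, $D_{m,s-1}$ is empty by (i). A split injection $M^s\to M^s$ at a point is an isomorphism by Lemma 3, so both conclusions follow. ∎

## 4. Balanced bundles

Sections of $L$ give a map $X\to\mathbb P^N_{\mathbb Z}$. This makes $K(\mathcal X)_{\mathbb Q}$ an algebra over
$$\Gamma=K_0(\mathbb P^N_{\mathbb Z})_{\mathbb Q}=\mathbb Q[h]/(h^{N+1}),\qquad[\mathcal O(a)]=e^{ah}.$$

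**Lemma 6.** *Every $y\in\Gamma$ of positive rank is a positive rational multiple of the class of a vector bundle.*

*Proof.* It is enough to show that $y$ lies in the real convex cone spanned by the classes of vector bundles. Indeed, a rational linear system with a nonnegative real solution has a nonnegative rational one.

If $y$ is not in this cone, some nonzero real linear form $\lambda$ is nonnegative on vector bundles and has $\lambda(y)\le0$. For $a\ge1$, the $a$-th powers of the coordinates give a surjection $\mathcal O^{N+1}\to\mathcal O(a)$, whose kernel is a vector bundle. Therefore
$$0\le\lambda(e^{ah})\le(N+1)\lambda(1).$$
The middle term is a polynomial in $a$, so it is constant. Hence $\lambda(h^i)=0$ for $i>0$, and $\lambda$ is a positive multiple of the rank. This contradicts $\lambda(y)\le0$. ∎

**Proposition 7.** *Suppose that $\mathcal X$ has a regular bundle.*

(a) *The ring $K(\mathcal X)_{\mathbb Q}$ has exactly one idempotent of rank one.*

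(b) *If $X$ is of finite type over $\mathbb Z$, then $\mathcal X$ has a balanced bundle.*

*Proof.* (a) We first show that every element of rank zero is nilpotent. It is enough to consider $[R']-[R]$, with $R$ and $R'$ regular of equal rank.

By Lemmas 2(c), 3 and 4, there are finitely many maps $R(-n_i)\to R'$ such that near every point of $X$ one of them is an isomorphism. The tensor product of these two-term complexes is a bounded acyclic complex of regular bundles. Its cycle sheaves are regular or zero, by Lemma 1 and descending induction. Hence
$$\prod_i\big([R']-e^{-n_ih}[R]\big)=0.$$
Since $h$ is nilpotent, so is $[R']-[R]$.

Now take any $z$ of rank one. Then $z^2-z$ is nilpotent. The element $z'=3z^2-2z^3$ also has rank one, and
$$z'^2-z'=(z^2-z)^2(4z^2-4z-3).$$
Iterating $z\mapsto z'$ therefore produces an idempotent of rank one. If $\varepsilon$ and $\varepsilon'$ are two such idempotents, then $\varepsilon-\varepsilon'$ is nilpotent and equal to its own cube. So it is zero.

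(b) It suffices to show that every class of positive rank is a positive rational multiple of the class of a regular bundle. Consider $z=[R]-[R']$, where the ranks are $a>b>0$.

Put $n=1+\dim X$, and choose an integer $q$ with $(a-b)q>n$. Apply Lemma 5 with $U=X$, $s=bq$ and $m=bq+n$. We obtain a surjection
$$\bigoplus_{i=1}^mR(-n_i)\to (R')^{aq},$$
whose kernel $D$ is regular. Then
$$aq\,z=\Big(aq-\sum_{i=1}^me^{-n_ih}\Big)[R]+[D].$$
The element in parentheses has rank $(a-b)q-n>0$. Lemmas 6 and 1 finish the proof. ∎

## 5. Proof of Theorem A

Uniqueness is Proposition 7(a).

For existence, write $X$ as a limit of schemes of finite type over $\mathbb Z$ with ample line bundles [TT, Appendix C]. The morphism $\pi$ descends to a finite stack over one of them [Ry, Appendix B]. Balanced bundles pull back to balanced bundles, so we may assume that $X$ is of finite type over $\mathbb Z$. By Proposition 7(b), it is then enough to find one regular bundle.

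### Step 1. Gluing over two affine opens

*If regular bundles exist over affine opens $U$ and $U'$, then one exists over $U\cup U'$.*

Choose balanced bundles $R$ over $U$ and $R'$ over $U'$. After taking multiples, they have equal rank. We may assume that the affine open $W=U\cap U'$ is nonempty. By Proposition 7(a), $[R]=[R']$ in $K(\mathcal X_W)_{\mathbb Q}$. After taking multiples again, this equality holds in $K(\mathcal X_W)$.

Over $W$, regular bundles are projective generators. So their short exact sequences split, and $R\oplus D\cong R'\oplus D$ for some regular bundle $D$ over $W$. For large $n$, the bundle $D$ is a direct summand of both $R^n$ and $(R')^n$.

It follows that $R\oplus R^n\cong R'\oplus R^n$. Applying this $n$ times gives $R^{2n}\cong (R')^n\oplus R^n$. By symmetry, $R^{2n}\cong (R')^{2n}$ over $W$. We glue along this isomorphism.

### Step 2. The affine case

Let $X$ be affine. Suppose first that regular bundles exist Zariski locally. Let $J$ be the set of $g\in\Gamma(X,\mathcal O)$ such that a regular bundle exists over $X_g$. This set is closed under multiplication by arbitrary elements. It is closed under addition by Step 1, since
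$$X_{g+g'}=X_{g(g+g')}\cup X_{g'(g+g')}.$$
So $J$ is an ideal contained in no maximal ideal, and $1\in J$.

In general, Lemma 2(a) gives a regular bundle over an affine étale cover $U\to X$. There is a finite locally free surjection $X'\to X$ that factors through $U$ Zariski locally on $X'$ [St, *More on Morphisms*, "Finite free locally dominates étale"]. Taking disjoint copies over the components of $X$, we make its degree constant.

By the previous paragraph, $\mathcal X_{X'}$ has a regular bundle $R'$. Its pushforward to $\mathcal X$ is a vector bundle. The fibre of the pushforward at a geometric point $\xi$ is filtered by fibres of $R'$ at points above $\xi$, and these points have the same stabilizer as $\xi$. So the pushforward is regular.

### Step 3. The majority construction

Consider the following statement.

> $(H_d)$ For every finite set $\Sigma$ of closed points of $X$, there are a coherent sheaf $A$ on $\mathcal X$ and a closed set $Z_A\subset X$ such that $Z_A\cap\Sigma=\emptyset$, $\dim Z_A\le d$, and $A$ is regular over $X\setminus Z_A$.

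The statement $(H_{\dim X})$ holds. Indeed, $\Sigma$ lies in an affine open, Step 2 gives a regular bundle over that open, and this bundle extends to a coherent sheaf on $\mathcal X$.

We need $(H_{-1})$. So let $d\ge0$, assume $(H_d)$, and fix $\Sigma$. We prove $(H_{d-1})$.

Apply $(H_d)$ three times to obtain sheaves $A,B,C$ whose bad sets $Z_A,Z_B,Z_C$ avoid $\Sigma$. When choosing $B$, also avoid a closed point on each $d$-dimensional component of $Z_A$. When choosing $C$, do the same for $Z_A\cup Z_B$. The pairwise intersections of the three bad sets then have dimension less than $d$. After taking multiples, $A,B,C$ have the same rank $r\ge\dim X$ off their bad sets.

Put $Z=Z_A\cup Z_B\cup Z_C$. On each $d$-dimensional component of $Z$, choose a closed point that lies in exactly one of the three bad sets. Let $T$ be the set of these points. Define
$$\bigoplus_{i=1}^{3r}F_i=(A\otimes B)^r\oplus(A\otimes C)^r\oplus(B\otimes C)^r,\qquad G=(A\otimes B\otimes C)^2.$$

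We check the hypotheses of Lemma 5, with $U=X\setminus Z$, $m=3r$ and $s=2r$. Over $U$, each $F_i$ is regular of rank $r^2$, and $G$ is regular of rank $2r\cdot r^2$.

Let $t\in T$, say $t\in Z_A$. Then $B$ and $C$ are regular near $t$. By Lemma 2(c), at $t$ we have $B\cong C$ and $B\otimes C\cong B^r$. Hence, *whatever the sheaf $A$ looks like at $t$*, we have there
$$A\otimes B\cong A\otimes C=:M_t,\qquad G\cong M_t^{2r}.$$
Let $I_t$ index the $2r$ summands that involve $A$. Points of $T$ in $Z_B$ or $Z_C$ are treated symmetrically.

Let $\psi$ be the map given by Lemma 5, and let $D=\ker\psi$. Over $U$, the sheaf $D$ is regular of rank $r^3$, by Lemma 1.

Near a point $t\in T\cap Z_A$, the map $\psi_{I_t}$ is an isomorphism. So $D$ projects isomorphically onto the remaining summands, which are $r$ twists of $B\otimes C$. Thus $D$ is regular of rank $r^3$ near $t$. The same holds near the other points of $T$.

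Therefore $D$ is regular outside a closed subset of $Z$ that misses $T$. This subset avoids $\Sigma$ and has dimension less than $d$. This proves $(H_{d-1})$, and by induction a regular bundle exists.

### Step 4. The remaining assertions

Return to a general Noetherian $X$, and let $R$ be regular of rank $r$. Regular representations are faithful, so the frame bundle $Y$ of $R$ is an algebraic space, and $\mathcal X=[Y/\mathrm{GL}_r]$.

Étale locally on $X$, take the finite flat cover $Z\to\mathcal X$ by an affine scheme from the proof of Lemma 2. Then $Y\times_{\mathcal X}Z$ is affine, and it is a finite cover of $Y$. By Chevalley's theorem, $Y$ is affine over $X$.

Finally, let $F$ be coherent. Since $R$ is generating, the map $R\otimes\pi^*\pi_*\mathcal Hom(R,F)\to F$ is surjective. Since $L$ is ample, $F$ is therefore a quotient of some $R(-n)^a$. ∎

## 6. Proof of Theorem B

Part (1) follows from Theorem A and Lemma 2(b). The independence of $R$ holds because $R\mapsto P_R(F)$ is additive on short exact sequences of regular bundles, which split locally on $X$.

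We now fix a generating sheaf $E$ and prove (2) and (3).

### 6.1. Morita equivalence

Put $H=\pi_*\mathcal Hom(E,-)$ and $\mathcal A=H(E)$. Then $\mathcal A$ is a coherent $\mathcal O_X$-algebra. Over an affine open of $X$, the bundle $E$ is a compact projective generator. By Morita theory, $H$ is an equivalence from $\operatorname{QCoh}(\mathcal X)$ to quasi-coherent right $\mathcal A$-modules, and it identifies the finitely presented objects.

Since $H$ is exact and commutes with direct sums, $H(F\otimes\pi^*N)=H(F)\otimes N$ for every quasi-coherent $N$ on $X$. So $\mathcal A$ and the equivalence commute with arbitrary base change $T\to S$. Since $H$ is also faithful, $F$ is $T$-flat if and only if $H(F)$ is.

On a geometric fibre, the support of $H(F)$ is the image of the support of $F$, so $H$ preserves dimension. The largest subsheaf of dimension less than $d$ in an $\mathcal A$-module is a submodule. Hence $F$ is pure if and only if the sheaf $H(F)$ is pure.

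Thus $\mathcal M$ is the stack of semistable $\mathcal A$-modules with Hilbert polynomial $P$, where semistability is tested on submodules. We call these simply *modules*. They have Harder–Narasimhan and Jordan–Hölder filtrations, by the usual formal arguments [HL, §§1.3, 1.5].

The Quot scheme and the quotient constructed below are defined globally over $S$. Their properties can be checked on a finite affine cover, with all constants chosen uniformly. So we may assume that $S$ is affine, regard $\mathcal A$ as an algebra on $\mathbb P^N_S$, and fix a surjection $\mathcal O(-c)^n\to\mathcal A$ with $c\ge0$.

### 6.2. Estimates

Let $d=\deg P$, and assume for now that $d\ge1$. For a sheaf $F$ of dimension at most $d$ on a geometric fibre, write
$$P_F(t)=r_F\frac{t^d}{d!}+a_F\frac{t^{d-1}}{(d-1)!}+\cdots.$$
If $r_F>0$, put $p_F=P_F/r_F$ and $\mu(F)=a_F/r_F$. Let $r,p,\mu$ be these invariants for $P$. The symbols $\mu_{\max}$ and $\mu_{\min}$ always refer to the underlying sheaf.

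We use three known results. They hold uniformly on the geometric fibres of $\mathbb P^N_{\mathbb Z}$.

* **(L1)** Pure sheaves with Hilbert polynomial $P$ and with $\mu_{\max}$ bounded above form a bounded family [La1, §4].
* **(L2)** There is a constant $C=C(r,d)\ge0$ such that $h^0(F)\le r_F[\mu_{\max}(F)+C]_+^d/d!$ for every pure $d$-dimensional $F$ with $r_F\le r$ [La2, Corollary 3.4]. Here $[y]_+=\max(y,0)$.
* **(G)** For a bounded family of pure $d$-dimensional sheaves, the saturated subsheaves with slope bounded below form a bounded family (Grothendieck; see [HL, Lemma 1.7.9]).

If $F$ is a semistable $d$-dimensional module with $r_F\le r$, then
$$\mu_{\max}(F)\le\mu(F)+c,\qquad\mu_{\min}(F)\ge\mu(F)-rc.\tag{1}$$
To see this, let $B\subset F$ be a slope-semistable subsheaf of maximal slope. The submodule $B\mathcal A$ is a quotient of $B(-c)^n$, so $\mu(B)-c\le\mu(B\mathcal A)\le\mu(F)$. This is the first inequality, and the second follows from it.

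Let $\mathfrak B$ be the family of pure sheaves with polynomial $P$ and
$$\mu_{\min}\ge\mu-1-c-C-rc.$$
It is bounded by (L1), and it contains the semistable modules with polynomial $P$, by (1). Put $\nu=\mu-r(c+C)-1$. Let $\mathfrak B'\supset\mathfrak B$ be the family of saturated subsheaves of slope at least $\nu$ in members of $\mathfrak B$. It is bounded by (G).

Choose $m>-\nu$ so large that the following hold.

* Every $F'\in\mathfrak B'$ is $m$-regular in the sense of Castelnuovo–Mumford, and $p_{F'}(m)-p(m)$ has the same sign as $p_{F'}(t)-p(t)$ for $t\gg0$.
* For $1\le r'\le r$,
$$(r'-1)(m+\mu+c+C)^d+(m+\nu+C)^d<d!\,r'p(m).\tag{2}$$
* We have
$$(m+\mu-1)^d<d!\,p(m).\tag{3}$$

Inequalities (2) and (3) hold for large $m$, by comparing the coefficients of $m^{d-1}$.

**Lemma 8.** *Let $F$ be a semistable module with polynomial $P$, and let $F'\ne0$ be a submodule. Then $h^0(F'(m))\le r_{F'}p(m)$. Equality holds if and only if $p_{F'}=p$, and in that case $F'$ is $m$-regular.*

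*Proof.* Suppose first that $F'$ is saturated. If $\mu(F')<\nu$, apply (L2) to the slope Harder–Narasimhan factors of the sheaf $F'(m)$. All have slope at most $m+\mu+c$, and the last has slope less than $m+\nu$. So (2) gives a strict inequality. If $\mu(F')\ge\nu$, then $F'\in\mathfrak B'$, and the claim follows from the choice of $m$.

For general $F'$, the inequality follows by passing to the saturation. If equality holds, the saturation twisted by $m$ is generated by sections of $F'(m)$, so $F'$ is saturated. If $p_{F'}=p$, then $F'$ is saturated by semistability. ∎

**Lemma 9.** *Let $F$ be a module with polynomial $P$, and let $V\to H^0(F(m))$ be a linear map with $\dim V=P(m)$. For a submodule $F'$, let $V_{F'}\subset V$ be the preimage of $H^0(F'(m))$. Assume that:*

(a) *$\dim V_{F'}\le r_{F'}p(m)$ for every submodule $F'$;*

(b) *there is a map of sheaves $\theta:F\to G$, where $G$ is pure with polynomial $P$ and $\ker\theta$ has dimension less than $d$.*

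*Then $F$ is semistable, and $V\to H^0(F(m))$ is bijective.*

*Proof.* The kernel of $\theta$ is the torsion submodule of $F$. Put $\bar F=F/\ker\theta$, and let $F''$ be the last Harder–Narasimhan quotient of the module $\bar F$. By (a), (1) and (L2),
$$r_{F''}p(m)\le h^0(F''(m))\le r_{F''}[m+\mu(F'')+c+C]_+^d/d!.$$
So $\mu(F'')\ge\mu-1-c-C$, by (3).

Applying (1) to all the Harder–Narasimhan factors gives $\mu_{\min}(\bar F)\ge\mu-1-c-C-rc$. Since $G/\bar F$ has dimension less than $d$, the same bound holds for $G$. Thus $G\in\mathfrak B$.

By (a) for $\ker\theta$, the map $V\to H^0(G(m))$ is injective, hence bijective. As $G(m)$ is globally generated, $\theta$ is surjective. It is then an isomorphism, because $P_F=P_G$. So $F\in\mathfrak B$ and $V\cong H^0(F(m))$.

If $F$ were not semistable, it would have a saturated submodule $F'$ with $p_{F'}>p$. Then $F'\in\mathfrak B'$, so $h^0(F'(m))>r_{F'}p(m)$. This contradicts (a). ∎

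**Lemma 10** (compare [HL, Proposition 4.4.2]). *Let $\mathcal F$ be a coherent sheaf on projective space over a discrete valuation ring. Suppose that it is flat over that ring and that its generic fibre is pure with polynomial $P$. Then its special fibre $F$ satisfies condition (b) of Lemma 9.*

*Proof.* Let $Z$ be the support of the torsion subsheaf of $F$, and let $j$ be the inclusion of the complement of $Z$ in the total space. The associated points of $\mathcal F$ have closures of dimension $d+1$, and $Z$ has codimension at least two in each of these closures. By Grothendieck's finiteness theorem [EGA, 5.11.1], $\mathcal G=j_*j^*\mathcal F$ is coherent.

The sheaf $\mathcal G$ is flat and has the same generic fibre as $\mathcal F$. So its special fibre $G$ has polynomial $P$. Moreover $G$ embeds in $j_*j^*F$, so $G$ is pure. The natural map $F\to G$ is an isomorphism off $Z$. ∎

If $d=0$, every nonzero module is semistable, and Lemmas 8–10 are immediate for any $m$. From now on $d\ge0$ is arbitrary.

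### 6.3. The quotient

We use geometric invariant theory over a Noetherian base, in the following form [Se; Al, Theorem 6.3.3 and §9]. Let $\mathrm{SL}(V)$ act linearly on a projective $S$-scheme $Q$. Then:

* the semistable and stable loci are open, and are given on geometric fibres by the Hilbert–Mumford criterion;
* the quotient $Q^{ss}/\!/\mathrm{SL}(V)$ is projective over $S$, and is an adequate moduli space for $[Q^{ss}/\mathrm{SL}(V)]$;
* two geometric points have the same image if and only if their orbit closures in $Q^{ss}$ meet;
* the stable locus is the preimage of an open subscheme of the quotient.

Let $V=\mathcal O_S^{P(m)}$. Let $Q$ be the scheme of module quotients $V\otimes\mathcal A(-m)\to F$ with polynomial $P$. It is closed in Grothendieck's Quot scheme. For $\ell\gg0$, it embeds equivariantly in the Grassmannian of rank $P(\ell)$ quotients of $V\otimes W$, where $W=H^0(\mathcal O(\ell-m-c))^n$.

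At a geometric point of $Q$, a subspace $V'\subset V_k$ generates a submodule $F'\subset F$. These submodules, and the kernels of the maps $V'\otimes\mathcal O(-m-c)^n\to F'$, form bounded families. So for $\ell\gg0$, the image of $V'\otimes W$ in $H^0(F(\ell))$ has dimension $P_{F'}(\ell)$, and only finitely many polynomials $P_{F'}$ occur.

The Hilbert–Mumford criterion for Grassmannians [Si, Proposition 1.14] then says, for $\ell\gg0$, that the point is GIT semistable if and only if
$$(\dim V')\,P\le P(m)\,P_{F'}\quad\text{for all }V'.\tag{4}$$
It is GIT stable if and only if (4) is strict for all $0\ne V'\ne V_k$.

Let $\Omega\subset Q^{ss}$ be the locus where $F$ is pure. It is open [EGA, 12.2.1].

**Claim.** *The locus $\Omega$ is also closed in $Q^{ss}$. Its geometric points are exactly the quotients for which $F$ is semistable and $V_k\to H^0(F(m))$ is bijective. Such a point is GIT stable if and only if $F$ is stable.*

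Suppose that $F$ is semistable and $V_k\cong H^0(F(m))$. For $V'\neq 0$, Lemma 8 gives $\dim V'\le r_{F'}p(m)$. If this is strict, then (4) is strict, by comparing leading coefficients. Otherwise $p_{F'}=p$ and $V'=H^0(F'(m))$, and (4) is an equality. By Lemma 8, every submodule with $p_{F'}=p$ arises in this way. So the point lies in $\Omega$, and it is GIT stable exactly when $F$ is stable.

Conversely, take a geometric point of $Q^{ss}$ in the closure of $\Omega$. It is the specialization of a point of $\Omega$ along a discrete valuation ring, so condition (b) of Lemma 9 holds by Lemma 10.

For any submodule $F'$, the subspace $V_{F'}$ generates a submodule of $F'$. Comparing leading coefficients in (4) gives condition (a). By Lemma 9, $F$ is semistable and $V_k\cong H^0(F(m))$. In particular the point lies in $\Omega$. This proves the claim.

**Proof of (2).** Let $F$ be a family of semistable modules with polynomial $P$ over a scheme $T$. By $m$-regularity, the pushforward of $F(m)$ to $T$ is locally free of rank $P(m)$, commutes with base change, and generates $F(m)$. By the claim, such a family together with a frame of this pushforward is the same as a map $T\to\Omega$. Hence
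$$\mathcal M\cong[\Omega/\mathrm{GL}(V)].$$

Since $\Omega$ is invariant, open and closed in $Q^{ss}$, it is cut out by an invariant idempotent. So it is the preimage of an open and closed subscheme $M\subset Q^{ss}/\!/\mathrm{SL}(V)$, and $M$ is projective over $S$.

Scalars act trivially on $\Omega$. So the reductive groups $\mathrm{SL}(V)$, $\mathrm{GL}(V)$ and $\mathrm{PGL}(V)$ have the same invariants on the affine preimage of any affine open of $M$. Therefore $\mathcal M\to M$ is an adequate moduli space.

**Proof of (3).** Limits in $Q$ under one-parameter subgroups are the associated graded modules of filtrations by submodules [HL, Lemma 4.4.3]. By Lemma 8, every Jordan–Hölder filtration of $F$ arises from a filtration of $V_k$. So the orbit closure of $F$ in $\Omega$ contains $\operatorname{gr}^{JH}F$, and S-equivalent modules have the same image in $M$.

Conversely, the unique closed orbit in the orbit closure of $F$ is reached by a one-parameter subgroup [Ke, Theorem 1.4]. The limit is semistable, so its graded pieces are semistable with reduced polynomial $p$. It is therefore S-equivalent to $F$. Hence modules with the same image in $M$ are S-equivalent.

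Finally, the stable locus $\Omega^s$ is the preimage of an open subscheme $M^s\subset M$. A stable module over an algebraically closed field $k$ has endomorphism algebra $k$, so its automorphism group scheme is $\mathbb G_m$. Thus $[\Omega^s/\mathrm{PGL}(V)]$ is an algebraic space.

An adequate moduli space morphism from an algebraic space is affine [Al, Theorem 4.3.1], hence an isomorphism. So $[\Omega^s/\mathrm{PGL}(V)]=M^s$, and $[\Omega^s/\mathrm{GL}(V)]\to M^s$ is a $\mathbb G_m$-gerbe. ∎

## References

* [AH] J. Alper, D. Halpern-Leistner, *The intrinsic approach to moduli theory*, arXiv:2603.21412.
* [Al] J. Alper, *Adequate moduli spaces and geometrically reductive group schemes*, Algebr. Geom. 1 (2014).
* [BHM] D. Bragg, J. Hall, S. Mathur, *Unipotent morphisms*, arXiv:2110.15041.
* [dJ] A. J. de Jong, *A result of Gabber*, preprint.
* [DM] S. Das, S. Majumder, *Construction of the moduli space of vector bundles on an orbifold curve*, arXiv:2406.16337.
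* [EGA] A. Grothendieck, *Éléments de géométrie algébrique IV*, Publ. Math. IHÉS 24, 28.
* [EHKV] D. Edidin, B. Hassett, A. Kresch, A. Vistoli, *Brauer groups and quotient stacks*, Amer. J. Math. 123 (2001).
* [HL] D. Huybrechts, M. Lehn, *The geometry of moduli spaces of sheaves*, Vieweg, 1997.
* [Ja] J. C. Jantzen, *Representations of algebraic groups*, 2nd ed., AMS, 2003.
* [Ke] G. Kempf, *Instability in invariant theory*, Ann. of Math. 108 (1978).
* [Kr] A. Kresch, *On the geometry of Deligne–Mumford stacks*, Proc. Sympos. Pure Math. 80 (2009).
* [KV] A. Kresch, A. Vistoli, *On coverings of Deligne–Mumford stacks and surjectivity of the Brauer map*, Bull. London Math. Soc. 36 (2004).
* [La1] A. Langer, *Semistable sheaves in positive characteristic*, Ann. of Math. 159 (2004).
* [La2] A. Langer, *Moduli spaces of sheaves in mixed characteristic*, Duke Math. J. 124 (2004).
* [Ma] S. Mathur, *The resolution property via Azumaya algebras*, arXiv:1711.04871.
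* [Ni] F. Nironi, *Moduli spaces of semistable sheaves on projective Deligne–Mumford stacks*, arXiv:0811.1949.
* [OO] N. Olander, M. Olsson, *Gerbes for trigonalizable group schemes*, arXiv:2508.21218.
* [OS] M. Olsson, J. Starr, *Quot functors for Deligne–Mumford stacks*, Comm. Algebra 31 (2003).
* [Pa] J. Pardon, *Enough vector bundles on orbispaces*, Compos. Math. 158 (2022).
* [Ry] D. Rydh, *Noetherian approximation of algebraic spaces and stacks*, J. Algebra 422 (2015).
* [Se] C. S. Seshadri, *Geometric reductivity over arbitrary base*, Adv. Math. 26 (1977).
* [Si] C. Simpson, *Moduli of representations of the fundamental group of a smooth projective variety I*, Publ. Math. IHÉS 79 (1994).
* [St] *The Stacks Project*.
* [Su] H. Sun, *Moduli spaces of coherent sheaves on projective Deligne–Mumford stacks over algebraic spaces*, arXiv:2101.00377.
* [To] B. Totaro, *The resolution property for schemes and stacks*, J. Reine Angew. Math. 577 (2004).
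* [TT] R. Thomason, T. Trobaugh, *Higher algebraic K-theory of schemes and of derived categories*, The Grothendieck Festschrift III, 1990.
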